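\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\DT}{\overline{\mathrm{DT}}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hf}{\frac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[Exponential networks and Donaldson--Thomas invariants]{Exponential networks and Donaldson--Thomas mirror symmetry for toric Calabi--Yau threefolds}
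\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponential networks on the mirror curve of an abelian Calabi--Yau orbifold $[\bC^3/G]$ compute its generalized Donaldson--Thomas invariants, for all charges and all quiver stability parameters. For the mirror curve of an arbitrary toric Calabi--Yau threefold, we prove that the network invariants exist and satisfy the Kontsevich--Soibelman formula, and that they are obtained from Donaldson--Thomas invariants of orbifolds by wall-crossing and degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{FLZ1}, Fang--Liu--Zong showed that the mirror curve of $\bP^1$ carries two kinds of information. Its Eynard--Orantin invariants give the Gromov--Witten invariants in all genera, and integrals over its cycles give the central charges of coherent sheaves. For toric Calabi--Yau threefolds, the analogue of the first statement is the remodeling conjecture. It is now a theorem for smooth threefolds \cite{EO}, for the orbifolds $[\bC^3/G]$ \cite{FLZ2}, and in general \cite{FLZ3}.

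The second statement is expected to have a much stronger form: the mirror curve should also \emph{count} the stable objects of each charge. This idea goes back to Klemm--Lerche--Mayr--Vafa--Warner \cite{KLMVW}. Eager--Selmani--Walcher \cite{ESW} developed it into exponential networks, a logarithmic version of the spectral networks of Gaiotto--Moore--Neitzke \cite{GMN2}. Banerjee--Longhi--Romo \cite{BLR1} attached indices to the jumps of these networks and predicted that they are generalized Donaldson--Thomas (DT) invariants. The correspondence has been tested for $\bC^3$, the conifold, local $\bP^2$ and local $\bP^1\times\bP^1$ \cite{ESW,BLR1,BLR2,BRSW}. For quadratic differentials there is a general theory, due to Bridgeland--Smith \cite{BS}. An exponential network, however, has infinitely many sheets and is not locally finite, even for $\bC^3$.

\subsection{Main results}
Our first result (Theorem \ref{thm:wall} in Section \ref{sec:wall}) provides the foundation. For any Newton polygon, the jump of the network at a critical phase is given by an automorphism of the form proposed in \cite{GMN2,BLR1}. These automorphisms satisfy the wall-crossing formula of \cite{KS} as the curve varies. We assume nothing about the shape of the critical network.

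Our main result (Theorem \ref{thm:main} in Section \ref{sec:main}) identifies the jumps. Let $G\subset SL_3(\bC)$ be any finite abelian group. Let $\Sigma$ be the mirror curve of $[\bC^3/G]$ in the quadratic framing, in a fixed neighborhood of the orbifold point, and let $Z$ be its period map. Then
$$
\overline{\Omega}_\Sigma(d)=\DT_Z(d)\qquad\text{for every dimension vector } d .
$$
The left side is the network index. The right side is the Joyce--Song invariant of the McKay quiver with potential. Every King stability parameter occurs (Corollary \ref{cor:king}), and the genus of $\Sigma$ can be arbitrarily large.

\subsection{The orbifold point and plane partitions}
The proof does not enumerate trajectories. We transport along lines joining the ends of the curve, and take two complementary semi-infinite minors $P_h$, $Q_h$ of the resulting matrix. We show that $P_h$ contains only charges on one side of the phase of the network, that $Q_h$ contains only charges on the other side, and that $P_hQ_h$ is a generating function of plane partitions. The same three properties characterize the DT invariants.

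Several ideas here come from earlier work. That the total wall-crossing automorphism can be computed from flags, or from a maximally degenerate network, is due to \cite{GMN1,Lo}. For triples of flags in finite rank, the cluster DT transformation was found by Goncharov--Shen \cite{GS}, and its relation to plane partitions appears in \cite{MS,We}. Sections \ref{sec:ansatz} and \ref{sec:pp} are an infinite rank version of these computations and of the chamber ansatz \cite{BFZ}. The lines we use are suggested by the coamoeba picture of \cite{FHKV}.

\subsection{The degeneration limit and general toric threefolds}
Every mirror curve is a component of a limit of mirror curves of orbifolds. Theorem \ref{thm:general} in Section \ref{sec:general} shows that its network invariants are obtained from DT invariants of McKay quivers by wall-crossing and restriction to a sublattice.

We do not construct Bridgeland stability conditions far from the orbifold point. There, and for polygons other than triangles, the invariants are therefore identified with the wall-crossing continuation of DT invariants, and not directly with counts of semistable objects.

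\section{A-model}

\subsection{The McKay quiver}
Let $G\subset SL_3(\bC)$ be a finite group of diagonal matrices, with diagonal entries $\rho_1,\rho_2,\rho_3\in\hG$. The McKay quiver has vertex set $\hG$, arrows $\rho\to\rho\rho_i$, and the cubic potential that makes the three kinds of arrows commute. Its modules are the finite length sheaves on $[\bC^3/G]$. For $d,e\in\bZ^{\hG}$, let
$$
\chi(d,e)=\sum_\rho d(\rho)e(\rho)-\sum_{\rho,i}d(\rho)e(\rho\rho_i),\qquad
\langle d,e\rangle=\chi(d,e)-\chi(e,d).
$$
Let $Z:\bZ^{\hG}\to\bC$ be additive, with positive real part on the basis vectors. A module is semistable if no nonzero submodule has larger $\arg Z$. Let $\DT_Z(d)\in\bQ$ be the generalized DT invariant of \cite[Section 7]{JS}.

\subsection{Wall-crossing automorphisms}
Take variables $x_\rho,y_\rho$, and define derivations by $\partial_d\,y^e=\langle d,e\rangle y^e$ and $\partial_d\,x_\rho=d(\rho)x_\rho$. A plane partition is a finite order ideal in $\bN^3$.

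\begin{theorem}[\cite{JS,MR}]\label{thm:JS}
The composition of the automorphisms
$$
\exp\Big(-\sum_{\arg Z(d)=\theta}(-1)^{\chi(d,d)}\DT_Z(d)\,y^d\partial_d\Big),
$$
with larger $\theta$ on the left, sends $x_\rho$ to
$x_\rho\sum_\pi\prod_{(a,b,c)\in\pi}y_{\rho\rho_1^a\rho_2^b\rho_3^c}$.
The sum is over plane partitions.
\end{theorem}

Indeed, the composition is independent of $Z$ by the wall-crossing formula \cite[Theorem 7.17]{JS}. For real $Z$ it is a single exponential. By \cite[Theorem 7.23]{JS}, the coefficient of $x_\rho y^d$ in the image of $x_\rho$ is then $(-1)^{\chi(d,d)+d(\rho)}$ times the noncommutative DT invariant framed at $\rho$. By \cite[Section 7]{MR}, this is the number of plane partitions with content $d$.

\subsection{The periodic quiver}\label{sec:periodic}
Let
$$
\cF=\{(m,k)\in\bZ^2: m+k\text{ odd}\},\quad
\ep_1=(-1,-1),\quad \ep_2=(-1,1),\quad \ep_3=(2,0).
$$
Define $\cF\to\hG$, $h\mapsto[h]$, by $[(1,0)]=1$ and $[h+\ep_i]=[h]\rho_i$. This is the quotient by
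$\Lambda=\{(a,b)\in\bZ^2:\rho_1^a\rho_2^b=1\}$,
where $(a,b)$ translates by $(a+b,a-b)$.

Let $\bZ\cF$ be the free abelian group with basis $\gamma_h$, $h\in\cF$. Write $\gamma(h)$ for the coefficients of $\gamma\in\bZ\cF$, write $|\gamma|$ for their sum, and let $[\gamma]\in\bZ^{\hG}$ be the image of $\gamma$. Put $Z(\gamma)=Z([\gamma])$. Define a skew form by
\begin{equation}\label{eq:form}
\langle\gamma_{h+\ep_i},\gamma_h\rangle=1,
\end{equation}
with non-adjacent basis vectors orthogonal. Define $x_h$, $y_h$ and $\partial_\gamma$ as before. We work in the ring $\bQ[[y]]$ of all formal sums of monomials in the $y_h$. Let
$$
\cM_h(y)=\sum_\pi\prod_{(a,b,c)\in\pi}y_{h+a\ep_1+b\ep_2+c\ep_3}.
$$

\begin{lemma}\label{lem:periodic}
There are unique numbers $w(\gamma)\in\bQ$, for $0\neq\gamma\in\bN\cF$, that are $\Lambda$-invariant and nonzero on finitely many orbits in each degree, such that the ordered composition of
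$$
\cK^{A}_\theta=\exp\Big(-\sum_{\arg Z(\gamma)=\theta}w(\gamma)\,y^\gamma\partial_\gamma\Big)
$$
sends $x_h$ to $x_h\cM_h$. They satisfy
\begin{equation}\label{eq:push}
\DT_Z(d)=(-1)^{\chi(d,d)}\sum_{\gamma \bmod\Lambda,\ [\gamma]=d}w(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Give $\cF$ the graph metric in which $h$ is adjacent to $h\pm\ep_i$. Consider the $\Lambda$-equivariant substitutions
\begin{equation}\label{eq:subst}
x_h\mapsto x_hf_h,\qquad y_h\mapsto y_h\prod_{i=1}^3 f_{h+\ep_i}/f_{h-\ep_i},
\end{equation}
where $f_h$ has constant term $1$ and each of its other monomials $y^\gamma$ is supported at distance less than $|\gamma|$ from $h$. They form a pro-unipotent group whose Lie algebra is graded by $\bN^{\hG}$. So the substitution with $f_h=\cM_h$ is uniquely an ordered composition of elements $\exp\xi_\theta$, where
$\xi_\theta x_h=x_h\sum_{\arg Z(\gamma)=\theta}\xi_{h,\gamma}y^\gamma$.

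A subgroup $\Lambda'\subset\Lambda$ of finite index belongs to a group $G'\supset G$; we mark its data by primes. Identify the variables modulo $\Lambda'$. Theorem \ref{thm:JS} and uniqueness of the factorization give
\begin{equation}\label{eq:cover}
\sum_{[\gamma]'=d}\xi_{h,\gamma}=-d([h]')\,(-1)^{\chi'(d,d)}\DT'_Z(d).
\end{equation}
Fix $N$, and choose $\Lambda'$ whose nonzero elements move points by more than $4N$. Let $|\gamma|=N$. If the support of $\gamma$ has diameter less than $2N$, put $w(\gamma)=(-1)^{\chi'(d,d)}\DT'_Z(d)$ with $d=[\gamma]'$. Otherwise put $w(\gamma)=0$.

We claim $\xi_{h,\gamma}=-\gamma(h)w(\gamma)$. If either side is nonzero, the support of $\gamma$ has diameter less than $2N$ and lies within distance $2N$ of $h$. Then only $\gamma$ can contribute to the left side of \eqref{eq:cover}, and $d([h]')=\gamma(h)$. This proves the claim. Taking $\Lambda'=\Lambda$ in \eqref{eq:cover} gives \eqref{eq:push}.
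\end{proof}

\subsection{The A-model functional equation}
Suppose that no $Z(\gamma)$ with $0\neq\gamma\in\bN\cF$ lies on $e^{\ii\theta}\bR$, and that $|\arg Z(\gamma)-\theta|<\pi$ for all such $\gamma$. Call a series with constant term $1$ \emph{$\theta$-positive} if all its other monomials $y^\gamma$ satisfy $\Im(e^{-\ii\theta}Z(\gamma))>0$. Define \emph{$\theta$-negative} similarly. Let $\cK^A_{>\theta}$ and $\cK^A_{<\theta}$ be the ordered compositions over the indicated phases.

\begin{proposition}\label{prop:A}
There are unique $\theta$-positive series $P_h$ and $\theta$-negative series $Q_h$ in $\bQ[[y]]$, for $h\in\cF$, such that
\begin{equation}\label{eq:FE}
P_hQ_h=\cM_h(Y),\qquad Y_h=y_h\prod_{i=1}^3P_{h-\ep_i}/P_{h+\ep_i}.
\end{equation}
For this solution, $Y_h=(\cK^A_{>\theta})^{-1}(y_h)$.
\end{proposition}

\begin{proof}
In each degree, \eqref{eq:FE} expresses the corresponding part of $P_h+Q_h$ through lower degrees. The sign conditions separate the two summands. This proves uniqueness.

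Define $P_h,Q_h$ by $(\cK^A_{>\theta})^{-1}x_h=x_h/P_h$ and $\cK^A_{<\theta}x_h=x_hQ_h$. The formula for $Y_h$ follows from \eqref{eq:subst}. Now apply $(\cK^A_{>\theta})^{-1}$ to $\cK^A_{>\theta}\cK^A_{<\theta}x_h=x_h\cM_h(y)$.
\end{proof}

\section{B-model}

\subsection{The mirror curve and its path algebra}
Let $\Lambda^\vee\subset\bQ^2$ be a lattice of rank two, with dual $\Lambda$. Let $\Delta$ be a convex lattice polygon, and put
$$
H=\sum_{q\in\Delta\cap\Lambda^\vee}c_qe^{q_1u+q_2v},\qquad
S=\{H=0\}\subset\bC^2,\qquad \Sigma=S/2\pi\ii\Lambda .
$$
Then $\Sigma$ is the mirror curve of a toric Calabi--Yau threefold with toric diagram $\Delta$. The choice of the coordinate $u$ is the framing. We call $\Sigma$ \emph{admissible} if:
\begin{enumerate}
\item its closure in the toric surface of $\Delta$ is smooth, avoids the torus fixed points, and is transverse to the boundary;
\item no edge of $\Delta$ is parallel to $(1,0)$;
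\item the zeros of $du$ on $\Sigma$ are simple.
\end{enumerate}
At each puncture, $\Re u\to\pm\infty$, and $v$ is an affine function of $u$ up to an exponentially small error. The map $u:S\to\bC$ is a branched covering with infinitely many sheets. The surface $S$ has one end, because it is a connected $\bZ^2$-cover in which punctures lift to half-planes. Hence the intersection form $\langle\ ,\ \rangle$ on $H_1(S)$ is nondegenerate.

The \emph{path algebra} is spanned over $\bQ$ by symbols $X_a$, where $a$ is a path in $S$ avoiding the ramification points, taken up to homology with fixed endpoints. The product $X_aX_b$ is concatenation, with $a$ first, or zero if the endpoints do not match. A small loop around a ramification point is set equal to $-1$. So, up to sign, $X_a$ depends only on the class of $a$ in $S$. Each $\gamma\in H_1(S)$ gives a central element $X_\gamma$, defined up to sign. Put
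$$
Z(a)=\int_av\,du .
$$
A \emph{class over $u$} is the class of a path from a sheet $i$ to a sheet $j$ over the point $u$. It is \emph{closed} if $i=j$. As $u$ moves, $dZ(a)=(v_j-v_i)\,du$, and $v_j\neq v_i$ unless $a$ is closed.

\subsection{Exponential networks}
Call $\theta$ \emph{generic} if $Z(a)\notin e^{\ii\theta}\bR\setminus\{0\}$ for all closed classes and all classes over branch values. This excludes countably many phases. When $e^{-\ii\theta}Z(a)$ is real, we call it the \emph{mass} of $a$. A non-closed class keeps a real mass along a smooth curve in the $u$-plane, its \emph{trajectory}, which we orient by increasing mass.

Near a ramification point over $u_0$, the short class joining the two sheets has $Z\sim \mathrm{const}\cdot(u-u_0)^{3/2}$. It gives three \emph{primary} trajectories leaving $u_0$. The set of \emph{solitons} is the smallest set of pairs $(u,a)$ that contains the primary trajectories and is closed under forward motion and under concatenation. For generic $\theta$, no soliton of positive mass is closed or lies over a branch value.

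Choose small disjoint discs about the ramification points of $\Sigma$. By admissibility, there is $\kappa>0$ such that $|v-v'|\geq2\kappa$ whenever $(u,v)\neq(u,v')$ lie on $S$ and $(u,v)$ is outside the lifted discs. Let $\|a\|$ be the least length of a representative of $a$, measured by $\kappa|du|$ outside the discs and by zero inside. Nearby curves are identified with $\Sigma$ outside the discs, compatibly with $u$. After decreasing $\kappa$, the same length serves for all of them.

\begin{lemma}\label{lem:length}
A soliton is represented by a path through a ramification point whose length is at most its mass. The solitons of mass at most $M$ belong to finitely many classes modulo $\Lambda$, and lie over a graph in $\bC$ that is finite modulo $\Lambda$.
\end{lemma}

\begin{proof}
A soliton is built along a tree of trajectories with primary leaves. The path that runs around the tree on the appropriate sheets represents it. Along each edge the mass grows by $|v_j-v_i||du|$, and the length by at most this amount. Paths of bounded length through ramification points form finitely many classes modulo $\Lambda$. The trajectories of these classes are level curves of harmonic functions, with Puiseux expansions at the branch values. Over a compact set they form a finite graph.
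\end{proof}

A \emph{network} assigns to each soliton a rational multiple $\mu X_a$, constant along the edges of these graphs. Its \emph{transport} $\Phi(\wp)$ along a short path $\wp$ in $\bC$ is the sum of the lifts of $\wp$, with a factor
$$
\exp\Big(\sum_a\pm\mu X_a\Big)
$$
inserted at each crossing. The sum is over the solitons at the crossing, and $\pm$ is the sign of the intersection of $\wp$ with the trajectory. The network is \emph{flat} if, for each $M$ and each point, the transport around a sufficiently small loop is $1$ modulo mass greater than $M$. This is the nonabelianization rule of \cite{GMN2,BLR1}, written on the logarithmic cover. See \cite{Ku} for existence in the case of finitely many sheets.

\begin{proposition}
For generic $\theta$ there is a unique flat network.
\end{proposition}

\begin{proof}
Only primary trajectories meet a branch value. Flatness there determines their coefficients, by the identity
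$$
\begin{pmatrix}0&1\\-1&0\end{pmatrix}
=\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
At any other vertex, the trajectory of a class $a$ has one incoming and one outgoing half. The coefficient of $X_a$ in the transport around the vertex is $\pm(\mu_{\rm out}-\mu_{\rm in})$, plus a polynomial in the coefficients of classes of smaller mass. Here $\mu_{\rm in}$ is zero or comes from a vertex at which $a$ has smaller mass. By Lemma \ref{lem:length}, we can solve for $\mu_{\rm out}$ by induction on the mass.
\end{proof}

Reversing all paths exchanges the networks of phases $\theta$ and $\theta+\pi$.

\subsection{Gauss decompositions}
Order the sheets over a segment $\wp$ with parameter $s$, and identify the fibers along it. A class from $i$ to $j$ is \emph{ascending} if $i<j$ and \emph{descending} if $i>j$. Let $\mathfrak m$ be a nilpotent algebra with a basis of classes, in which a product is either the concatenation or zero. Every element of $1+\mathfrak m$ has unique decompositions
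$$
LDU=U'D'L',
$$
where $L-1,L'-1$ are descending, $U-1,U'-1$ are ascending, and $D,D'$ are diagonal. Let $\wt_s(a)=\Im(e^{-\ii\theta}Z(a))$, evaluated at the point $s$.

\begin{lemma}\label{lem:gauss}
Let $\theta$ be generic. Suppose that $\Phi(\wp)$ is computed in such a truncation $1+\mathfrak m$, with finitely many crossings. Suppose that $\wt_s(a)$ is strictly increasing for ascending classes in $\mathfrak m$, and strictly decreasing for descending ones. Then the entries of $D$ are $\theta$-positive and those of $D'$ are $\theta$-negative.
\end{lemma}

\begin{proof}
We add one crossing at a time, and show also that all classes in $U$ have weight at least $0$ at the last crossing. At the next crossing $s$, the classes in $U-1$ then have positive weight. The new factor $g$ has weight zero. So $Ug$ lies in the subalgebra $\wt_s\geq0$, and so do its Gauss factors $L_1,D_1,U_1$.

Taking the weight zero part is a homomorphism on this subalgebra. Hence the weight zero part of $D_1$ is the diagonal Gauss factor of $g$. This is $1$, since no concatenation of solitons at one point is closed. The new decomposition is $(LDL_1D^{-1})(DD_1)U_1$, which completes the induction. The proof for $D'$ is the same with the opposite signs.
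\end{proof}

\subsection{Critical networks}\label{sec:critical}
Fix an admissible curve $\Sigma_0$, any phase $\theta_0$, and $M>0$. In this subsection, mass refers to $p_0=(\Sigma_0,\theta_0)$. Call a nontrivial class over $u$, closed or not, \emph{short} if its mass is defined and lies in $[\,\|a\|,M)$. A concatenation of short classes is short or has mass at least $M$.

The trajectories of the short non-closed classes over a large region $|\Re u|\leq R$ form a graph $\cG$, finite modulo $\Lambda$. Among its vertices we include the branch values and the points where a mass reaches $M$. A \emph{graph system} assigns, $\Lambda$-equivariantly, an element $g_e$ to a small transversal of each edge $e$, such that:
\begin{enumerate}
\item[(a)] $g_e$ is the sum of the lifts of the transversal, plus a combination of classes that are short along $e$;
\item[(b)] the product around each vertex is $1$, modulo classes of mass at least $M$ at that vertex.
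\end{enumerate}

Each generic $p=(\Sigma,\theta)$ close to $p_0$ gives a graph system $g(p)$. Indeed, by Lemma \ref{lem:length}, its solitons with $|Z|\leq M+1$ belong to a fixed finite list of classes modulo $\Lambda$. By compactness, each occurs only near points where it is short or has mass at least $M$. Discard the classes of mass at least $M$, and let $g_e(p)$ be the transport across $e$. Flatness in a thin neighborhood of $\cG$ shows that $g_e(p)$ does not depend on the transversal, and gives (b).

For a compact rational $1$-cycle $\eta$ on $S$, let $\partial_\eta X_a=\langle\eta,a\rangle X_a$, for paths $a$ with endpoints off $\eta$. Consider the $\Lambda$-invariant automorphisms
\begin{equation}\label{eq:K}
\cK=\exp\Big(\sum_\gamma X_\gamma\,\partial_{\eta_\gamma}\Big),
\end{equation}
where $\eta_\gamma$ lies over $\cG$ and the closed class $\gamma$ is short at every point of $\eta_\gamma$. If $\langle\eta_\gamma,a\rangle\neq0$, a shortest representative of $a$ meets $\eta_\gamma$, and we can insert a short loop of class $\gamma$ there. It follows that, modulo mass at least $M$, these automorphisms form a group which acts on graph systems.

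\begin{lemma}\label{lem:rigid}
This action is free and transitive.
\end{lemma}

\begin{proof}
A term $X_\gamma\partial_{\eta_\gamma}$ of least mass changes the diagonal of $g_e$ by the coefficients of the chain $\eta_\gamma$. So the action is free.

Let $g\neq g'$ be graph systems. Let $M_0$ be the least mass attained on the closed edges by a class occurring in some $\delta_e=g'_e-g_e$. In mass zero, (b) forces the primary coefficients, so $M_0>0$. At each vertex, subtract the two relations (b) and keep the terms of mass $M_0$. We get
\begin{equation}\label{eq:linear}
\sum_e\widetilde\delta_e=0 .
\end{equation}
Here $\widetilde\delta_e$ is the mass $M_0$ part of $\delta_e$, moved to a fixed sector by the mass zero part of the transport. That part consists of lifts of paths and, at a branch value, primary factors.

For closed $\gamma$ of mass $M_0$, the coefficients of $X_\gamma$ on the diagonals of the $\delta_e$ define a $1$-chain $\eta_\gamma$ over $\cG$. It is finite, since $\gamma$ is short only on a bounded set. Take the trace of \eqref{eq:linear} over the one or two sheets through a point of $S$. This shows that $\eta_\gamma$ is a cycle. Apply \eqref{eq:K} with these cycles to $g$. Then no closed class of mass $M_0$ occurs in any $\delta_e$.

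The remaining terms in \eqref{eq:linear} lie on outgoing trajectories, by minimality of $M_0$. We claim that they are linearly independent. We may treat each class over the vertex separately.
\begin{itemize}
\item A class between two distinct unramified points has one outgoing trajectory.
\item A class between distinct points, one or both ramified, has two or four branches. Each has one outgoing trajectory, and all of these have the same tangent ray. At most one primary trajectory of each point has that direction. So moving the branches to one side of the ray is a unitriangular change of basis.
\item A closed class $\gamma$ at a ramification point has three outgoing trajectories. The corresponding terms are $X_\gamma$ times the logarithms of the three primary factors, written in a common sector. These are nilpotent $2\times2$ matrices with distinct kernels, so they are independent.
\end{itemize}
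Thus no difference of mass $M_0$ remains. Only finitely many values of $M_0<M$ can occur, so the process ends.
\end{proof}

Let $\cK_{pp'}$ be the element that carries $g(p)$ to $g(p')$. Its action on closed classes depends only on the homology classes $[\eta_\gamma]$, and it determines them by nondegeneracy. Let $\Gamma^\pm(p)$ be the set of short closed classes with $\pm\Im(e^{-\ii\theta}Z(\gamma))>0$ at $p$.

\begin{lemma}\label{lem:sign}
Let $C\subset H_1(S)$ be closed under addition. Suppose that it contains $\Gamma^+(p)\cup\Gamma^+(p')$, or that it contains $\Gamma^-(p)\cup\Gamma^-(p')$. Then $[\eta_\gamma]=0$ in $\cK_{pp'}$ for every $\gamma\notin C$.
\end{lemma}

\begin{proof}
Order the sheets over a transversal by $\Im(e^{-\ii\theta_0}v\,du/ds)$, breaking ties arbitrarily. The trajectories of the short classes on the edge run along the edge, so Lemma \ref{lem:gauss} applies to $g_e(p)$.

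Let $b$ be a closed path on $S$ transverse to the lifted graph. At each crossing, replace the piece of $b$ by the corresponding entry of the Gauss factor $D$ of $g_e(p)$. Call the product $Y_b(p)$. It is $X_b$ times a series with constant term $1$ in the classes of $\Gamma^+(p)$. The automorphisms \eqref{eq:K} preserve Gauss decompositions, so
\begin{equation}\label{eq:Yb}
\cK_{pp'}Y_b(p)=Y_b(p').
\end{equation}
In the first case, take $\gamma\notin C$ of least mass with $[\eta_\gamma]\neq0$. The coefficient of $X_\gamma X_b$ is $\langle\eta_\gamma,b\rangle$ on the left of \eqref{eq:Yb}, and zero on the right. This holds for all $b$, contradicting nondegeneracy. In the second case, use $D'$.
\end{proof}

\subsection{The wall-crossing formula}\label{sec:wall}

\begin{Theorem}[Jumps and wall-crossing]\label{thm:wall}
Let $\Sigma$ be an admissible curve.
\begin{enumerate}
\item For every $\theta$, the transport at phase $\theta-0$ is carried to the transport at phase $\theta+0$, in the sense of Lemma \ref{lem:rigid} for every $M$, by an automorphism
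$$
\cK_\theta(\Sigma)=\exp\Big(\sum_{\gamma}X_\gamma\partial_{\eta_\gamma}\Big).
$$
Here $Z(\gamma)\in e^{\ii\theta}\bR_{>0}$, and $\gamma$ is represented by a loop of length at most $|Z(\gamma)|$. The action of $\cK_\theta(\Sigma)$ on closed classes is uniquely determined.
\item Let $\theta_1<\theta_2<\theta_1+\pi$ be generic for $\Sigma$. Let $\cK_{(\theta_1,\theta_2)}$ be the composition of the $\cK_\theta$ over $\theta_1<\theta<\theta_2$, with larger $\theta$ on the left, acting on closed classes. Up to any given bound on $|Z(\gamma)|$, it is unchanged by sufficiently small deformations of $\Sigma$.
\end{enumerate}
\end{Theorem}

\begin{proof}
In the setting of Section \ref{sec:critical}, we have $\cK_{pp''}=\cK_{p'p''}\cK_{pp'}$. If $\Gamma^+(p)=\Gamma^+(p')$, the two cases of Lemma \ref{lem:sign} show that $\cK_{pp'}$ acts trivially on closed classes.

For (1), take $p_0=(\Sigma,\theta)$, and let $p,p'$ have generic phases just below and just above $\theta$. By the previous paragraph, the action of $\cK_{pp'}$ on closed classes does not depend on this choice. By freeness in Lemma \ref{lem:rigid}, it is compatible with increasing $M$.

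For (2), first let $p,p'$ be near a point $p_0$ and have the same curve. The composition of the $\cK_\theta$ between their phases carries transport to transport, so it satisfies \eqref{eq:Yb}. That equation determines the action on closed classes. Hence this composition agrees with $\cK_{pp'}$ modulo mass at least $M$.

Now divide $[\theta_1,\theta_2]$ by generic phases $\vartheta_i$, so that each interval lies in one of the neighborhoods of Section \ref{sec:critical}. For $\Sigma'$ close to $\Sigma$, choose phases $\vartheta'_i$ close to $\vartheta_i$ and generic for $\Sigma'$. The points $(\Sigma,\vartheta_i)$ and $(\Sigma',\vartheta'_i)$ have the same $\Gamma^+$. So the two curves have the same automorphism on each interval, modulo mass at least $M$. The sector is convex, so for large $M$ the discarded terms affect only classes with large $|Z|$.
\end{proof}

Let $\Gamma$ be the group of coinvariants $H_1(S)_\Lambda$. The kernel of $\Gamma\to H_1(\Sigma)$ is generated by the class of the compact torus, on which $Z$ is a nonzero constant. So the length bound in (1) gives a locally uniform support property on $\Gamma$. Theorem \ref{thm:wall} therefore says that the $\cK_\theta$ form a continuous family of stability data in the sense of \cite[Section 2]{KS}. The underlying $\Gamma$-graded Lie algebra consists of the invariant derivations $\sum X_\gamma\partial_{\eta_\gamma}$. By \cite[Section 2.3]{KS}, such a family over a path is determined by its initial member, through universal Lie polynomials.

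\section{The orbifold point and plane partitions}

Let $G$ and $\Lambda$ be as in Section \ref{sec:periodic}. The mirror curve of $[\bC^3/G]$ is given by
$$
H_c=e^{u_1}+e^{u_2}-1+\sum_qc_qe^{q_1u_1+q_2u_2}.
$$
Here $q$ runs over the points of $\Lambda^\vee$ in the triangle with vertices $(0,0),(1,0),(0,1)$, other than the vertices. We use the quadratic framing $u=u_1+u_2$, $v=(u_1-u_2)/2$. At the orbifold point $c=0$, the surface $S$ is
$$
2\cosh v=e^{-u/2}.
$$
This is the curve $x=Y+Y^{-1}$ of \cite{FLZ1} in logarithmic coordinates. It is admissible, and so is the curve for small $c$.

\subsection{Slicing the curve}
Put $\alpha=e^{\ii\theta/2}$. The words left and right refer to $s=\Re(\alpha^{-1}u)$, and the words up and down refer to $\Im(\alpha^{-1}u)$. For $n\in\bZ+\hf$, let $\ell_n=2\pi\ii n+\alpha\bR$. For $m\in\bZ$, \emph{strip $m$} is the region between $\ell_{m-1/2}$ and $\ell_{m+1/2}$.

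\begin{lemma}\label{lem:slice}
The following hold for all small $c$ and all $\theta$ in a neighborhood of $[-\pi/2,\pi/2]$.
\begin{enumerate}
\item Over a thin band about $\ell_n$, the values of $\Im(\alpha^{-1}v)$ on different sheets differ by at least a positive constant. We label the sheets in increasing order by $j\in\bZ+\hf$, so that $v_j\to\pi\ii j$ on the right when $c=0$.
\item Over strip $m$, the surface $S$ is a disjoint union of double covers, which we call blocks, indexed by $k\equiv m\bmod2$. Block $(m,k)$ has one ramification point, and contains the sheets $k\pm\hf$ of both boundary lines.
\item Going up through strip $m$ on the far right preserves the labels. On the far left, the sheet of block $(m,k)$ with $v=u/2+O(1)$ rises from $k-\hf$ to $k+\hf$. The sheet with $v=-u/2+O(1)$ falls from $k+\hf$ to $k-\hf$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c=0$ and $|\theta|\leq\pi/2$. The difference $z$ of two sheets either lies in $2\pi\ii\bZ\setminus\{0\}$, or satisfies $e^{-u}=e^z(1+e^{-z})^2$. In the first case $z\notin\alpha\bR$. In the second case, suppose that $u\in\ell_n$ and $z=\alpha r$, where we may take $r\geq0$. Taking logarithms gives
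$$
\big|2\log(1+e^{-\alpha r})\big|\geq\pi\cos(\theta/2)>2 .
$$
But if $r|\sin(\theta/2)|\leq\pi/2$, then $e^{-\alpha r}$ lies in the right half of the unit disc. Otherwise $|e^{-\alpha r}|<e^{-\pi/2}$. In both cases $|\log(1+e^{-\alpha r})|\leq1$, a contradiction.

On the right $v\to\pi\ii(\bZ+\hf)$, and on the left $v\mp u/2\to2\pi\ii\bZ$. So at both ends of $\ell_n$, the limits of $\Im(\alpha^{-1}v)$ are the numbers $\pi j\cos(\theta/2)$. The symmetry $v\mapsto-v$ shows that sheet $j$ has the same limit at both ends. This gives (1) and (3). Strip $m$ contains the single branch value $-2\log2+2\pi\ii m$, whose monodromy is read off from (3). This gives (2).

At each puncture, $v$ minus a real multiple of $u$ extends holomorphically and depends continuously on $c$. So $\Im(\alpha^{-1}v_j)$ varies uniformly continuously with $c$, $\theta$ and parallel shifts of the line. The statements therefore persist.
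\end{proof}

Shifting the lines slightly, we may assume that they contain no vertex of the network. For each $j$, join the lifts with label $j$ of all the lines $\ell_n$ on the far right. We set paths in this contractible set equal to $1$. Let $t_{m,k}$ be the rising path on the far left of block $(m,k)$. The falling path is then $-t_{m,k}^{-1}$. Every path between labeled sheets becomes $\pm t^\beta E_{ij}$, where $t^\beta$ is a Laurent monomial and $E_{ij}$ is a matrix unit.

The blocks are glued like the vertices of a square lattice whose faces are indexed by $\cF$. So $H_1(S)=\bZ\cF$. For $h=(m,k)\in\cF$, the cycle $\gamma_h$ is the class of
$$
y_h=t_{m+1,k}/t_{m-1,k}.
$$
It crosses $\ell_{m\pm1/2}$ upward on sheet $k-\hf$ and downward on sheet $k+\hf$. Writing each $t_{m,k}$ through lifts of the two adjacent lines, one finds that the intersection form is \eqref{eq:form}. The periods are $\Lambda$-invariant, so they define $Z:\bZ^{\hG}\to\bC$. At $c=0$ we have $Z(\gamma_h)=4\pi^2$ (Appendix \ref{app}). Thus $Z$ is a stability function for small $c$.

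\subsection{Positivity and transport between the ends}
Let $\theta$ be generic. For a class $a$ over a point of strip $m$, and $k\in\bZ$, let $\nu_{n,k}(a)$ be the net number of times $a$ crosses $\ell_n$ downward on sheets $j>k$. Call $a$ \emph{effective} if all $\nu_{n,k}(a)\geq0$. A closed class is effective exactly when it lies in $\bN\cF$. For real $r$, define
$$
\deg_r(t^\beta E_{ij})=\sum_{m',k}\beta_{m',k}\,(m'-r).
$$
Then $\deg_m a=\sum_{n,k}\nu_{n,k}(a)$, and $\deg_ry_h=2$.

\begin{lemma}\label{lem:effective}
Every soliton is effective. The solitons in strip $m$ with $\deg_m\leq N$ belong to finitely many classes modulo the translations in $\Lambda$ that fix $u$.
\end{lemma}

\begin{proof}
Along a trajectory, $\alpha^{-1}(v_j-v_i)\cdot\alpha^{-1}\dot u>0$. So an ascending soliton crosses $\ell_n$ downward, and a descending one crosses upward. The path around the tree runs forward on sheet $j$ and backward on sheet $i$. In both cases it crosses downward on the higher sheet and upward on the lower one. Each crossing therefore adds $1$ to $\nu_{n,k}$ for all $k$ between $i$ and $j$. In particular, the path visits at most $2N+1$ blocks.
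\end{proof}

A soliton in the band about $\ell_n$ is effective for both adjacent strips, since the line can be moved to either side of it. The same holds for products of such solitons. Now $\deg_n$ is the mean of $\deg_{n\pm1/2}$, so every nontrivial such product has $\deg_n\geq\hf$. An effective class from $i$ to $j$ in strip $m$ has $|i-j|\leq2\deg_m+1$, and $|\deg_{n+1/2}-\deg_{n-1/2}|=|i-j|$. So the three degrees $\deg_n$, $\deg_{n\pm1/2}$ define the same completion on these products.

Each trajectory crosses $\ell_n$ at most once, because $\wt_s$ is monotone. Hence the transport along the whole of $\ell_n$, from left to right, converges in this completion. Call it $A_n$.

\begin{proposition}\label{prop:transfer}
We have $A_{m-1/2}=C_mA_{m+1/2}$, where $C_m$ is block diagonal. Its block on the sheets $(k-\hf,k+\hf)$, for $k\equiv m$, has the form
$$
\begin{pmatrix}0&t_{m,k}\\-t_{m,k}^{-1}&*\end{pmatrix}.
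$$
\end{proposition}

\begin{proof}
Work modulo $\deg_m>N$. For each of the finitely many relevant classes, as $s\to\pm\infty$ in the strip,
$$
\Im(e^{-\ii\theta}Z(a))=s\,\Im\big(\alpha^{-1}(v_j-v_i)\big)+O(1).
$$
The limit of the coefficient of $s$ is an affine function of the height. By Lemma \ref{lem:slice}, it has the same nonzero sign on both boundary lines, unless we are on the left and $i,j$ lie in one block. In that case $\Re(e^{-\ii\theta}Z(a))\sim\pm s^2/2$. The sign is positive only if $a$ runs from the falling sheet to the rising sheet.

So the transport up the far right is $1$, and the transport up the far left has the stated form. In the rectangle between these two sides, the solitons of degree at most $N$ have bounded mass and form a finite graph. Flatness at its vertices gives the identity.
\end{proof}

\subsection{The chamber ansatz}\label{sec:ansatz}
Write $A_n=L_nD_nU_n=U'_nD'_nL'_n$. In bounded degree, the monomials in row $j$ of these matrices involve only variables $t_{m,k}$ with $k$ at bounded distance from $j$. Effective classes cannot cancel each other in products. So the infinite products and limits of minors below converge coefficient by coefficient. For $h=(m,k)\in\cF$, define
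$$
P_h=\prod_{j<k}D_{m-1/2,j},\qquad Q_h=\prod_{j>k}D'_{m-1/2,j}.
$$
These lie in $\bQ[[y]]$. By Lemma \ref{lem:gauss}, $P_h$ is $\theta$-positive and $Q_h$ is $\theta$-negative. For $k\equiv m$, put
\begin{equation}\label{eq:tau}
\tau_{m,k}=t_{m,k}\,\frac{D_{m+1/2,\,k+1/2}}{D_{m-1/2,\,k-1/2}},\qquad
V_m=1+\sum_{k\equiv m}\tau_{m,k}E_{k-1/2,\,k+1/2}.
\end{equation}

\begin{lemma}\label{lem:ansatz}
\begin{enumerate}
\item For $k\equiv m$, the product $D_{n,k-1/2}D_{n,k+1/2}$ is the same for $n=m-\hf$ and $n=m+\hf$.
\item $U_n=V_{n+1/2}V_{n+3/2}V_{n+5/2}\cdots$.
\item For $h=(m,k)\in\cF$,
$$
Y_h:=\frac{\tau_{m+1,k}}{\tau_{m-1,k}}=y_h\prod_{i=1}^3P_{h-\ep_i}/P_{h+\ep_i}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take the block Gauss decomposition $A_{m+1/2}=\mathbf L\mathbf B\mathbf U$ for the blocks of strip $m$. By Proposition \ref{prop:transfer}, that of $A_{m-1/2}$ is $(C_m\mathbf LC_m^{-1})(C_m\mathbf B)\mathbf U$. The blocks of $C_m$ have determinant $1$, which gives (1).

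Let $B$ be a block of $\mathbf B$. The corresponding block of $C_m\mathbf B$ has first row $t_{m,k}(B_{21},B_{22})$. So the off-diagonal entries of the upper Gauss factors of the two blocks differ by
$$
\frac{B_{22}}{B_{21}}-\frac{B_{12}}{B_{11}}=\frac{\det B}{B_{11}B_{21}}=\tau_{m,k}.
$$
Hence $U_{m-1/2}=V_mU_{m+1/2}$. For $n'>n$, the classes in $U_{n'}-1$ are ascending with $\deg_{n'}>0$, so they have $\deg_n>n'-n$. This gives (2).

By (1), $P_{(m,k)}$ may also be computed on $\ell_{m+1/2}$. Therefore
$$
\tau_{m,k}=t_{m,k}\,\frac{P_{(m,k-1)}P_{(m,k+1)}}{P_{(m-1,k)}P_{(m+1,k)}},
$$
and (3) follows.
\end{proof}

\subsection{The B-model functional equation}\label{sec:pp}

\begin{proposition}\label{prop:B}
We have $P_hQ_h=\cM_h(Y)$ for all $h\in\cF$.
\end{proposition}

\begin{proof}
Fix $h=(m,k)$. For a partition $\lambda=(\lambda_0\geq\lambda_1\geq\cdots)$, let
$$
I_\lambda=\{k+\tfrac12+a-\lambda_a: a\geq0\}.
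$$
Let $[A]_\lambda$ be the minor with rows $I_\lambda$ and columns $I_\emptyset$. It is defined by keeping the indices below $K$ and letting $K\to\infty$. From $A=U'D'L'$ we get $[A_{m-1/2}]_\emptyset=Q_h$.

\smallskip
\emph{Step 1: moving the minor downward.} Let $\delta_N=(N,N-1,\dots,1)$ and $n=m-N-\hf$, and let
$$
W=\{(m-1-a-b,\ k+a-b): a,b\geq0,\ a+b<N\}.
$$
Consider the blocks of strip $m-N$. The set $I_{\delta_{N-1}}$ contains only the upper sheet of each of the $N$ blocks that lie in $W$. It contains both sheets or neither sheet of every other block. Replacing these $N$ upper sheets by the lower ones gives $I_{\delta_N}$. Proposition \ref{prop:transfer} and induction on $N$ therefore give
\begin{equation}\label{eq:step1}
[A_n]_{\delta_N}=Q_h\prod_{r\in W}t_r .
\end{equation}
The same induction, using \eqref{eq:tau} and Lemma \ref{lem:ansatz}(1), gives
\begin{equation}\label{eq:step1b}
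\prod_{j\in I_{\delta_N}}D_{n,j}\prod_{r\in W}\frac{\tau_r}{t_r}=\frac{\Pi}{P_h},
\qquad \Pi:=\prod_jD_{m-1/2,j}.
\end{equation}

\smallskip
\emph{Step 2: nonintersecting paths.} By the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
[A_n]_{\delta_N}=\sum_{\lambda\supset\delta_N}\det L_n[I_{\delta_N},I_\lambda]\ \prod_{j\in I_\lambda}D_{n,j}\ [U_n]_\lambda .
\end{equation}
By Lemma \ref{lem:ansatz}(2), $[U_n]_\lambda$ is a sum over families of non-colliding particles that move from $I_\lambda$ to $I_\emptyset$. At time $m'>n$ a particle may step from $k'-\hf$ to $k'+\hf$, if $k'\equiv m'$, with weight $\tau_{m',k'}$.

Particle $a$ makes $\lambda_a$ steps. Number them backward by $b=0,\dots,\lambda_a-1$. Step $b$ has $k'=k+a-b$, so its time has the form
$$
m'=m-1-a-b+2\pi_{a,b},\qquad \pi_{a,b}\in\bZ .
$$
The order of the steps says that $\pi_{a,b+1}\leq\pi_{a,b}$. The absence of collisions says that $\pi_{a+1,b}\leq\pi_{a,b}$. The condition $m'>n$ says that $2\pi_{a,b}\geq a+b+1-N$.

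For $\lambda=\delta_N$, these conditions say exactly that $\pi$ is the height function of a plane partition with base inside $\delta_N$. Raising $\pi_{a,b}$ from $e$ to $e+1$ multiplies the weight by $Y_{h+b\ep_1+a\ep_2+e\ep_3}$. So $[U_n]_{\delta_N}$ equals $\prod_W\tau_r\cdot\cM_h(Y)$, up to plane partitions with more than $N$ boxes.

If $\lambda\neq\delta_N$, then $\lambda$ contains a cell with $a+b=N$, and there $\pi_{a,b}\geq1$. Hence $\pi\geq1$ on at least $(a+1)(b+1)-1\geq N$ cells of $\delta_N$, while $\pi\geq0$ on all of $\delta_N$. The remaining steps, and the entries of $L_n$ and $D_n$, have $\deg_n\geq0$. So these terms of \eqref{eq:CB} exceed the degree of $\prod_Wt_r$ by at least $2N$.

\smallskip
\emph{Step 3: normalization.} Combining \eqref{eq:step1}, \eqref{eq:step1b} and \eqref{eq:CB}, and letting $N\to\infty$, we get $P_hQ_h=\Pi\,\cM_h(Y)$. Now let $k\to-\infty$ with $m$ fixed. Then $P_h\to1$ and $\cM_h(Y)\to1$, so $\Pi=\prod_jD'_{m-1/2,j}$. Thus $\Pi$ is both $\theta$-positive and $\theta$-negative, and $\Pi=1$.
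\end{proof}

\subsection{Donaldson--Thomas mirror symmetry}\label{sec:main}
When the jumps have the form $\cK_\theta=\exp(-\sum w_\Sigma(\gamma)y^\gamma\partial_\gamma)$, define the \emph{network index}
$$
\overline\Omega_\Sigma(d)=(-1)^{\chi(d,d)}\sum_{\gamma\bmod\Lambda,\ [\gamma]=d}w_\Sigma(\gamma).
$$
The sign is a quadratic refinement of the intersection form on $\Sigma$. For example, if $\chi([\gamma],[\gamma])$ is odd, a jump $X_a\mapsto X_a(1+y^\gamma)^{\langle\gamma,a\rangle}$ contributes $1/r^2$ to the index of $r[\gamma]$. This is the usual contribution of a single saddle.

\begin{Theorem}[DT mirror symmetry for {$[\bC^3/G]$}]\label{thm:main}
There is a neighborhood of the orbifold point in which every mirror curve $\Sigma$ has the following property. The only charges in the jumps of its network are $\pm\gamma$ with $\gamma\in\bN\cF$, and $\cK_\theta(\Sigma)=\cK^A_\theta$ on $\bQ[[y]]$ for $|\theta|\leq\pi/2$. Hence $w_\Sigma(\pm\gamma)=w(\gamma)$, and for every nonzero $d\in\bN^{\hG}$,
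$$
\overline\Omega_\Sigma(\pm d)=\DT_Z(d),
$$
where $Z$ is the period map of $\Sigma$.
\end{Theorem}

\begin{proof}
For generic $\theta$, Lemma \ref{lem:ansatz}(3) and Proposition \ref{prop:B} show that the minors $P_h,Q_h$ solve \eqref{eq:FE}. By Proposition \ref{prop:A},
$$
Y_h(\theta)=(\cK^A_{>\theta})^{-1}(y_h).
$$
Hence $\cK^A_{\theta_0}$ carries $Y_h(\theta_0-0)$ to $Y_h(\theta_0+0)$, for every $\theta_0$. We show that $\cK_{\theta_0}(\Sigma)$ does the same.

Fix $h$ and $N$, and let $\theta$ be close to $\theta_0$. Modulo degree greater than $N$, the series $Y_h(\theta)$ is computed from the transports along the sides of finitely many fixed long rectangles, as in Proposition \ref{prop:transfer}. By \eqref{eq:tau}, it is the product, along a closed path, of diagonal Gauss factors on the horizontal sides and of entries of the transports on the vertical sides, or their inverses. This expression is preserved by automorphisms of the form \eqref{eq:K}.

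We may take the sides transverse to the graph $\cG$ of Section \ref{sec:critical}. Choose $M$ larger than $|Z|$ for all effective classes of degree at most $N$ over these rectangles. By Lemma \ref{lem:effective} and the construction in Lemma \ref{lem:rigid}, all the charges $\gamma$ in $\cK_{\theta_0}(\Sigma)$ are effective. So $\cK_{\theta_0}(\Sigma)$ carries these transports at $\theta_0-0$ to those at $\theta_0+0$, modulo degree greater than $N$. It therefore does the same for $Y_h$.

The $Y_h$ are coordinates on $\bQ[[y]]$, so $\cK_{\theta_0}(\Sigma)=\cK^A_{\theta_0}$ there. By nondegeneracy of the intersection form, $w_\Sigma=w$. The remaining phases are obtained by reversing paths. The formula for the index is \eqref{eq:push}.
\end{proof}

\begin{corollary}\label{cor:king}
Let $d$ be a dimension vector, and let $\zeta\in\bR^{\hG}$ satisfy $\zeta(d)=0$. Then the DT invariant of $\zeta$-semistable modules of dimension $d$ equals $\overline\Omega_\Sigma(d)$ for some mirror curves $\Sigma$ arbitrarily close to the orbifold point.
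\end{corollary}

\begin{proof}
By Lemma \ref{lem:periods}, for small $\epsilon>0$ there are $c$ and $\theta$ with $\Im(e^{-\ii\theta}Z)=\epsilon\zeta$. A module of dimension $d$ is then $Z$-semistable exactly when $\zeta\leq0$ on all its submodules.
\end{proof}

For trivial $G$, Theorem \ref{thm:JS} and MacMahon's formula give $\DT(n)=-\sum_{r\mid n}r^{-2}$. So the integer index of $n$ D0-branes is $-1$ for every $n$, as found in \cite{BLR1}.

\section{The degeneration limit and general toric threefolds}\label{sec:general}

Let $\Sigma=\{H=0\}$ be any admissible curve, with any polygon $\Delta$ and any framing. Rescaling $(u,v)$ multiplies $Z$ by a positive constant and does not change the network. Neither does multiplying $H$ by a monomial. After these operations, we may assume that $\Lambda^\vee$ contains the exponents of $H_0=e^{u_1}+e^{u_2}-1$, and that $\Delta$ lies inside its Newton triangle. Then $\Lambda$ is the lattice of a finite abelian group $G\subset SL_3(\bC)$.

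Let $\Sigma_\epsilon=\{H+\epsilon H_0=0\}$. For all but finitely many $\epsilon$, this is an admissible mirror curve of $[\bC^3/G]$. For small $\epsilon$, it contains a copy of a large compact part of $\Sigma$. This gives a map $H_1(S)\to H_1(S_\epsilon)$ that preserves the intersection form, and is therefore injective.

\begin{Theorem}[General toric Calabi--Yau threefolds]\label{thm:general}
Let $\theta_1<\theta_2<\theta_1+\pi$ be generic for $\Sigma$, and let $\gamma\in H_1(S)$.
\begin{enumerate}
\item For small $\epsilon\neq0$, the $X_\gamma$-terms of $\log\cK_{(\theta_1,\theta_2)}$ are the same for $\Sigma$ and for $\Sigma_\epsilon$.
\item The automorphisms $\cK_\theta(\Sigma_\epsilon)$ are obtained from the DT invariants $w$ of Lemma \ref{lem:periodic} by the Kontsevich--Soibelman formula, along any path of admissible curves from the orbifold point to $\Sigma_\epsilon$.
\item In every jump of the network of $\Sigma$, the class $[\eta_\gamma]$ is a rational multiple of $\gamma$. So each charge has a well defined index, which is computed by (1) and (2).
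\end{enumerate}
\end{Theorem}

\begin{proof}
(1) Fix $M$. Let $B\subset\Sigma$ be a compact deformation retract that contains the ramification discs. Let $B'$ be its neighborhood of radius $3M+3$ for the length $\|\cdot\|$. For small $\epsilon$, the curve $\Sigma_\epsilon$ contains a small deformation of $B'$. On it the bound $|v-v'|\geq2\kappa$ still holds, against all other sheets $v'$ of $S_\epsilon$.

By the proof of Lemma \ref{lem:length}, the part of a soliton's path that lies over $B'$ has length at most its mass. The path passes through a ramification point, and there is none in $B'\setminus B$. So a soliton of mass at most $M+1$ either stays within distance $M+1$ of $B$, or stays at distance at least $2M+2$ from $B$. Solitons of the two kinds cannot be concatenated. Modulo mass at least $M$, the jumps therefore split into two commuting factors.

The charges in the second factor have zero intersection with $H_1(S)$, so they do not lie in $H_1(S)$. The first factor depends only on the deformation of $B'$. The proof of Theorem \ref{thm:wall}(2) uses only this compact part of the curve, so it identifies the first factor with the automorphism of $\Sigma$.

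(2) The admissible polynomials with the given Newton triangle form a nonempty Zariski open set, so such paths exist. Apply Theorem \ref{thm:main} at the start of the path and Theorem \ref{thm:wall} along it.

(3) We have
$$
[X_\gamma\partial_\gamma,X_{\gamma'}\partial_{\gamma'}]=\langle\gamma,\gamma'\rangle X_\gamma X_{\gamma'}\partial_{\gamma+\gamma'}.
$$
So the derivations with $[\eta_\gamma]\in\bQ\gamma$ form a graded Lie subalgebra. It contains the logarithms of the jumps at the orbifold point, by Theorem \ref{thm:main}. By (2) it contains those of $\Sigma_\epsilon$, and by (1) those of $\Sigma$.
\end{proof}

\appendix

\section{Periods at the orbifold point}\label{app}

\begin{lemma}\label{lem:periods}
At $c=0$ we have $Z(\gamma_h)=4\pi^2$. The map $(c,\theta)\mapsto\Im(e^{-\ii\theta}Z)\in\bR^{\hG}$ is a submersion at $(0,0)$.
\end{lemma}

\begin{proof}
At $c=0$ all the $\gamma_h$ are translates of each other under $\bZ^2$, so we may take $h=(1,0)$. By the symmetry $v\mapsto-v$, we have $Z(\gamma_h)=-2\int v\,du$. The path of integration goes up on sheet $\hf$, from the ramification point of block $(0,0)$ to that of block $(2,0)$. Along it, $u$ increases by $4\pi\ii$, and $v$ goes once around the simple pole $\pi\ii/2$ of $du=-2\tanh v\,dv$. So $Z(\gamma_h)=-2\cdot(\pi\ii/2)\cdot4\pi\ii=4\pi^2$.

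At $c=0$, the coordinate $X=e^{u_1}$ makes $S$ the maximal abelian cover of $\bC\setminus\{0,1\}$. Both $\gamma_h$ and the Pochhammer contour freely generate $H_1(S)$ over $\bZ[\bZ^2]$. So they agree up to sign and translation. Hence
$$
\frac{\partial Z(\gamma_h)}{\partial c_q}\Big|_{c=0}=\pm\oint_{\gamma_h}X^{q_1-1}(1-X)^{q_2-1}\,dX
$$
has absolute value $4\pi^2/\prod_{i=1}^3\Gamma(1-q_i)$, where $q_3=1-q_1-q_2$. This is nonzero, since $0\leq q_i<1$. Translation by $(a,b)$ multiplies the integral by $e^{2\pi\ii(aq_1+bq_2)}$. So, as a function on $\hG$, the derivative is a nonzero multiple of the character given by $q\in\Lambda^\vee/\bZ^2$.

Every nontrivial character, or its inverse, arises from such a point $q$. Since $c_q$ is complex, the image of the differential contains the real and imaginary parts of all nontrivial characters. The derivative in $\theta$ supplies the constants.
\end{proof}

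\end{document}
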